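\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Es}{E^s}
\newcommand{\Ec}{E^c}
\newcommand{\Eu}{E^u}
\newcommand{\J}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{\bf Remark}
\newtheorem*{notation}{\bf Notation}
\numberwithin{equation}{section}

\title{Ergodicity and transitivity with one-dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a closed manifold of any dimension, a conservative partially hyperbolic
$C^{2+\beta}$ diffeomorphism with one-dimensional center is ergodic if and
only if it is transitive.
\end{abstract}

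\section{Introduction}

An ergodic diffeomorphism has a dense orbit. We prove the converse for
partially hyperbolic systems with one-dimensional center. For these systems,
ergodicity is therefore a topological property.

\begin{thm}\label{main}
Let $f:M\to M$ be a conservative partially hyperbolic $C^{2+\beta}$
diffeomorphism of a closed manifold, where $\beta>0$, and suppose its center
bundle is one-dimensional. If $f$ is transitive, then it is ergodic.
\end{thm}

Nothing is assumed about the dimension or topology of $M$, about dynamical
coherence, or about bunching.

The background is the program of Pugh and Shub \cite{PS}, which derives
ergodicity from accessibility. When the center is one-dimensional, accessible
systems are ergodic \cite{BW,HHU1}, and they form an open and dense set
\cite{HHU1}. It remains to understand the systems outside this set. In
dimension three, Rodriguez Hertz, Rodriguez Hertz and Ures proposed that
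ergodicity fails for only one reason.

\begin{conjecture}[Hertz--Hertz--Ures]\label{hhu}
A non-ergodic conservative partially hyperbolic diffeomorphism of a closed
$3$-manifold has an embedded torus tangent to $\Es\oplus\Eu$.
\end{conjecture}

Hammerlindl and Ures \cite{HU} studied this question for systems on $\T^3$
homotopic to Anosov. They proved that a non-ergodic example would be
topologically conjugate to a linear Anosov map, and extended this to $\T^d$
under further hypotheses. The conjugacy might be singular, so ergodicity did
not follow. They did obtain it for $3$-normally hyperbolic systems, where the
holonomy along $\Es\oplus\Eu$ is $C^2$ and Herman's ergodicity theorem for
circle diffeomorphisms \cite{Her} applies. Gan and Shi \cite{GS} later closed
the gap on $\T^3$. Conjecture~\ref{hhu} has now been settled by Fenley and
Potrie, using their classification in dimension three; see \cite{FP} and the
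account in \cite{Feng2}.

No such classification is available in higher dimensions. There, the gap left
in \cite{HU} is an instance of the following conjecture, recorded in
\cite{Feng2}.

\begin{conjecture}[Nassiri]\label{nassiri}
A transitive conservative partially hyperbolic $C^{1+\beta}$ diffeomorphism
with one-dimensional center is ergodic.
\end{conjecture}

Feng proved this for systems with quasi-isometric center \cite{Feng1} and in
dimension three \cite{Feng2}. Hammerlindl \cite{Ham} described the ergodic
components of AB-systems, a class containing skew products over nilmanifold
automorphisms. Theorem~\ref{main} proves Conjecture~\ref{nassiri} on every
manifold for diffeomorphisms of class $C^{2+\beta}$. Our argument does not
reach lower regularity. The statement is false for two-dimensional center, as
shown by the product of an Anosov automorphism with one of Furstenberg's
minimal, non-ergodic, area-preserving maps of $\T^2$ \cite{Fur}.

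When $f$ is not transitive, topology still determines its ergodic
decomposition.

\begin{thm}\label{components}
Let $f$ be as in Theorem~\ref{main}, but not necessarily transitive. Every
invariant measurable set agrees, up to measure zero, with a countable
intersection of invariant open sets. Moreover, on a set of full measure, two
points have the same Birkhoff averages for all continuous functions if and only
if their orbits have the same closure.
\end{thm}

We also obtain a form of Conjecture~\ref{hhu} in all dimensions, in which the
torus is replaced by a hypersurface that is not known to be compact.

\begin{cor}\label{leaf}
Let $f$ be as in Theorem~\ref{components}. If $f$ is not ergodic, then no
accessibility class is dense, and there is a periodic immersed hypersurface
tangent to $\Es\oplus\Eu$ in which periodic points are dense. In particular,
$f$ is ergodic if it has no periodic points.
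\end{cor}

The main difficulty is a foliation or lamination tangent to $\Es\oplus\Eu$,
whose topological properties must be turned into measurable ones. This
resembles the questions of Ghys, Sullivan and Hector about groups of $C^2$
circle diffeomorphisms, surveyed in \cite{DKN}. Here, however, the holonomy is
only known to be $C^{1+\alpha}$ for some small $\alpha$. We use the dynamics of
$f$ to make up for the missing derivative.

Theorem~\ref{main} is proved in Sections~\ref{lamination} and~\ref{proof},
Theorem~\ref{components} in Section~\ref{compsec}, and Corollary~\ref{leaf} in
Section~\ref{leafsec}.

\section{Definitions}

Let $M$ be a closed connected Riemannian manifold with volume $m$. A
diffeomorphism $f$ is \emph{conservative} if it has a finite invariant measure
equivalent to $m$. It is then \emph{ergodic} if each invariant measurable set
is null or has null complement. It is \emph{transitive} if every non-empty
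invariant open set is dense.

We use partial hyperbolicity in the point-wise sense. That is, there are an
invariant splitting $TM=\Es\oplus\Ec\oplus\Eu$ and constants $C>0$ and $\nu<1$
such that
\[
 \|Tf^n v^s\|\le C\nu^n\min\{1,\|Tf^n v^c\|\},\qquad
 \|Tf^{-n} v^u\|\le C\nu^n\min\{1,\|Tf^{-n} v^c\|\}
\]
for all $n\ge0$ and all unit vectors $v^*\in E^*$ at a common point. A
\emph{center curve} is a $C^1$ curve tangent to $\Ec$. Such curves exist
through every point, and we never need them to be unique.

A set is \emph{saturated} if it is both a union of stable leaves and a union of
unstable leaves. The \emph{accessibility class} of a point is the smallest
saturated set containing it. Let $\Gamma$ be the union of those accessibility
classes which are not open.

\begin{notation}
From now on, $f$ satisfies the hypotheses of Theorem~\ref{components} with
$0<\beta<1$. The letter $C$ and the notation $O(\cdot)$ stand for constants
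which depend only on $f$ and on the charts and arcs fixed in
Section~\ref{lamination}.
\end{notation}

\section{Outline and Externalities}

An invariant set $X$ may be taken to be saturated, and the essential case is
$X\subset\Gamma$. On curves transverse to $\Gamma$, we single out the arcs in
which the complement of $X$ has density at most $\eta$. Density is measured
with weights which make this notion invariant under M\"obius maps and closed
under overlapping unions.

Moving such an arc by $f$ or by a holonomy may increase its density slightly,
so we raise $\eta$ and repeat. Each increase forces some arcs to merge, and we
would like to bound it by the resulting gain in $\sum|J|^{1+\gamma}$, summed
over maximal arcs $J$. The holonomy is too rough for this to hold arc by arc.
However, it can be rough on an arc only when some iterate of that arc is much
longer. The longer arc undergoes the same merger at nearly the same stage, and
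its gain pays for the increase. As a result, $\eta$ stays small throughout, and
the process produces an invariant open set approximating $X$.

The arcs are a variant of those in Riesz's rising sun lemma. Gaining an order
of smoothness by discarding M\"obius maps is the principle behind cross-ratio
estimates in one-dimensional dynamics \cite{dMvS}. Lemma~\ref{center} is a form
of the invariant section argument of \cite{HPS,PSW}.

We use the standard facts that the invariant bundles are H\"older continuous
and that stable and unstable leaves are uniformly $C^{2+\beta}$, together with
the following results. The first combines the Hopf argument with
\cite[Section 5]{BW}; the center bunching required there is automatic for
one-dimensional center.

\begin{thm}[Burns--Wilkinson \cite{BW}]\label{bw}
The set of Lebesgue density points of an $f$-invariant measurable set is
saturated.
\end{thm}

This set of density points is also Borel and invariant, and it differs from the
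original set by measure zero.

\begin{thm}[Hertz--Hertz--Ures \cite{HHU1}]\label{lam}
The set $\Gamma$ is closed and invariant. The accessibility classes in $\Gamma$
form a lamination by $C^1$ hypersurfaces tangent to $\Es\oplus\Eu$.
\end{thm}

We call these hypersurfaces the \emph{leaves} of $\Gamma$. Inside each of them,
the stable and unstable foliations have local product structure.

\begin{thm}[Journ\'e \cite{Jou}; see also \cite{Wil}]\label{journe}
Consider two continuous, uniformly transverse foliations of complementary
dimensions with uniformly $C^{2+\beta}$ leaves. A function which is uniformly
$C^{2+\beta}$ along the leaves of both is $C^{2+\beta}$, with local bounds
depending only on the bounds for these data.
\end{thm}

\begin{thm}[Whitney; see {\cite[Chapter VI]{Ste}}]\label{whitney}
Let $p$ be a function on a compact set $S\subset\R^d$, and let $0<\alpha<1$.
Suppose there is an $\alpha$-H\"older family of linear maps $L_x$, $x\in S$,
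with $|p(x')-p(x)-L_x(x'-x)|\le C|x'-x|^{1+\alpha}$ on $S$. Then $p$ extends to
a $C^{1+\alpha}$ function on $\R^d$.
\end{thm}

The last result is needed only for Corollary~\ref{leaf}.

\begin{prop}[Hertz--Hertz--Ures \cite{HHU2}; see
{\cite[Proposition 3.3]{HU}}]\label{boundary}
A closed invariant union of leaves of $\Gamma$, other than $\varnothing$ and
$M$, contains a periodic leaf in which periodic points are dense for the
intrinsic topology.
\end{prop}

\section{The lamination}\label{lamination}

Fix a smooth one-dimensional foliation transverse to $\Es\oplus\Eu$, and call
its leaves \emph{vertical}. An \emph{arc} is a bounded open interval in the
arclength parametrization of a vertical leaf, and $|\cdot|$ denotes length
measure on such a leaf.

Cover $M$ by finitely many charts $(v,z)\in\R^{d-1}\times\R$ in which the
vertical leaves are the lines $v=\text{const}$ and $z$ is arclength. In each
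chart, $\Es\oplus\Eu$ is given by an equation $dz=p\cdot dv$, and the plaques
of $\Gamma$ are graphs $z=\Phi(v)$ with $\nabla\Phi=p$. Below, the exponent
$\alpha\in(0,\beta]$ is decreased finitely many times.

\begin{lemma}\label{center}
In each chart there is a H\"older function $\lambda$ such that, if a center
curve of signed length $\ell$ joins $x$ to $x'$, then
\[
 p(x')-p(x)=\ell\,\lambda(x)+O(|\ell|^{1+\alpha}).
\]
\end{lemma}

\begin{proof}
Passing to a finite cover and an iterate, we may suppose that $\Ec$ is spanned
by a unit vector field $e$ with $Tf\,e=Je$ and $J>0$. Let $\omega$ be the
one-form with kernel $\Es\oplus\Eu$ and $\omega(e)=1$, so that
$f^*\omega=J\omega$. Write $x_k=f^k(x)$, $x'_k=f^k(x')$ and
$J_k(x)=J(x_0)\cdots J(x_{k-1})$. We treat small $\ell>0$; the case $\ell<0$ is
the same.

Choose $\Lambda>1$ with $J\le\Lambda$. Define $b>0$ by $\nu=\Lambda^{-b}$, and
fix $\epsilon\in(0,1)$ with $(1+b)(1-\epsilon)>1$. Let $n$ be the first time at
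which either $\nu^n\le\ell^2$ or the $n$-th iterate of the curve has length at
least $\ell^\epsilon$. Then $n=O(\log\ell^{-1})$, and all iterates up to time
$n$ have length $O(\ell^\epsilon)$.

We compute in exponential charts at the points $x_k$. As $e$ and $J$ are
H\"older, there is $\kappa>0$ such that, for $k\le n$,
\begin{equation}\label{close}
 J_k(x')=J_k(x)(1+O(\ell^\kappa)),\qquad
 x'_k-x_k=\ell J_k(x)\bigl(e(x_k)+O(\ell^\kappa)\bigr).
\end{equation}
Take a unit vector $\xi\in\Es_x$ and put $\xi_k=Tf^k\xi$. Applying
$f^*\omega=J\omega$ along the orbit of $x'$ gives the identity
\[
 \omega_{x'}(\xi)=\sum_{k<n}
 \frac{\omega_{x'_{k+1}}\bigl((Df_{x'_k}-Df_{x_k})\xi_k\bigr)}{J_{k+1}(x')}
 +\frac{\omega_{x'_n}(\xi_n)}{J_n(x')}.
\]
If $\nu^n\le\ell^2$, the last term is $O(\ell^2)$ by domination. Otherwise
$J_n(x')\ge\ell^{\epsilon-1}/C$ and $\nu^n\le\ell^{b(1-\epsilon)}$, so the last
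term is $O(\ell^{(1+b)(1-\epsilon)})$. In both cases $\nu^n$ is bounded by a
fixed positive power of $\ell$. Using \eqref{close}, the bound
$\|\xi_k\|\le C\nu^k$, and the H\"older continuity of $D^2f$ and $\omega$, we
obtain
\[
 \omega_{x'}(\xi)=\ell\sum_{k\ge0}
 \frac{\omega_{x_{k+1}}\bigl(D^2f_{x_k}(e(x_k),\xi_k)\bigr)}{J(x_k)}
 +O(\ell^{1+\alpha}).
\]
The $k$-th term of the series is $O(\nu^k)$, and its H\"older constant in
$(x,\xi)$ grows at most exponentially in $k$. Hence the sum is H\"older.

The same argument for $f^{-1}$ handles $\xi\in\Eu_x$. Since
$\omega_{x'}(e(x))=1+O(\ell^\kappa)$, this gives an expansion of the required
form for the slope of $\ker\omega_{x'}$ over $\ker\omega_x$ in the exponential
chart. A smooth change of chart preserves the form of the expansion.
\end{proof}

\begin{prop}
In each chart, the restriction of $p$ to $\Gamma$ extends to a $C^{1+\alpha}$
function.
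\end{prop}

\begin{proof}
Project the stable and unstable foliations of a plaque $z=\Phi(v)$ to the
$v$-plane. By Theorem~\ref{journe}, the functions $\Phi$ are uniformly
$C^{2+\beta}$.

Given nearby points $x,x'\in\Gamma$, a center curve through $x$ meets the
plaque of $x'$ at a point $x''$ within distance $C\,d(x,x')$ of both. Apply
Lemma~\ref{center} between $x$ and $x''$, and Taylor's formula for $\nabla\Phi$
between $x''$ and $x'$. This shows first that $p$ is Lipschitz on $\Gamma$. By
Gronwall's inequality, the plaques of $x$ and $x'$ are then $O(d(x,x'))$-close
in $C^0$. Interpolating with the $C^{2+\beta}$ bound shows that $D^2\Phi$ is a
H\"older function on $\Gamma$.

Let $L_x$ be the linear map which equals $\lambda(x)$ on the unit center vector
and equals the leafwise derivative of $p$ on $\Es\oplus\Eu$. It is H\"older in
$x$. The vectors $x''-x$ and $x'-x''$ lie within $O(d(x,x')^{1+\alpha})$ of
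$\Ec_x$ and $\Es_x\oplus\Eu_x$ respectively. So the same two expansions give
the hypothesis of Theorem~\ref{whitney}.
\end{proof}

From now on, $p$ denotes the extension. To \emph{slide} a point from one
vertical line of a chart to another, solve $dz=p\cdot dv$ over the straight
segment joining their $v$-coordinates. By uniqueness of solutions, a point of
$\Gamma$ slides inside its plaque, and a point outside $\Gamma$ stays outside.

Fix $r_0>0$ small compared with the charts. A \emph{step based at $x$} is a
pair $(x,x')$ of points of $\Gamma$ such that either $x'=f^{\pm1}(x)$, or $x$
and $x'$ are at distance at most $r_0$ inside a leaf. The reverse of a step is
a step. Parametrize the vertical leaves through $x$ and $x'$ with these points
at $0$. The step gives a map between these leaves, as follows.

If $x$ and $x'$ lie in one plaque, sliding gives a map $H$ with $H(0)=0$. The
variational equation shows that
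\begin{equation}\label{H}
 |\log H'|\le C\,d(x,x'),\qquad
 |\log H'(s)-\log H'(t)|\le C\,d(x,x')|s-t|^\alpha.
\end{equation}

If $x'=f(x)$, apply $f$ and then slide to the vertical leaf of $x'$. Call the
resulting map $F_x$. Since $f$ is $C^{2+\beta}$, it displaces the point with
parameter $t$ from $f(x)$ by $t\,(g_1,g_2)$ in the coordinates $(v,z)$, where
$g_1$ and $g_2$ are $C^{1+\beta}$ in $(x,t)$. Sliding subtracts
$t\,g_1\cdot\bar p$ from the $z$-coordinate, where $\bar p$ is the average of
$p$ along the solution. This average is $C^{1+\alpha}$ in $(x,t)$. Therefore
\begin{equation}\label{F}
 F_x(t)=t\,g(x,t),\qquad g\in C^{1+\alpha}.
\end{equation}
By transversality, $g$ is bounded away from zero for $x$ near $\Gamma$ and
small $t$. The case $x'=f^{-1}(x)$ is the same. We always orient the target so
that the map of a step is increasing.

These maps are uniformly $C^{1+\alpha}$ diffeomorphisms on a fixed small
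interval $[-r_1,r_1]$. They preserve every invariant saturated subset of
$\Gamma$. Their restrictions to $\Gamma$ do not depend on the charts. If $K$ is
a short arc containing $x$, with endpoints in $\Gamma$, we say that the step
\emph{carries} $K$ to the arc bounded by the images of these endpoints.

By compactness, we may fix arcs $T_1,\dots,T_q$ such that every point of
$\Gamma$ is joined by a step to the middle third of one of them.

We now measure how far these maps are from being M\"obius. For an increasing
$C^1$ map $h$ and points $a<y\le t$, put
\[
 u_h(t)=\frac{h'(t)}{h'(y)}
 \left(\frac{(t-a)(h(y)-h(a))}{(y-a)(h(t)-h(a))}\right)^2.
\]
Up to a constant factor, $h$ pulls back the density $(t-h(a))^{-2}dt$ to
$u_h(t)(t-a)^{-2}dt$. The function $u_h$ is identically $1$ when $h$ is
M\"obius, and it is multiplicative under composition. Set $\gamma=\alpha/2$.

\begin{lemma}\label{onestep}
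For small $a<0\le t$, let $D(x,a,t)=\log u_{F_x}(t)$, computed with $y=0$. Then
\[
 |D(x,a,t)|\le C\,t(t-a)^\alpha.
\]
Suppose that $F_x$ and $F_{x'}$ are built from the same charts, and that
$d(x,x')$, $|\log(a'/a)|$ and $|\log(t'/t)|$ are at most $\epsilon\le C$. Then
\[
 |D(x,a,t)-D(x',a',t')|\le C\epsilon^\gamma\,t(t-a)^\gamma.
\]
\end{lemma}

\begin{proof}
Put $\theta(x,t)=\partial_t\bigl(g(x,0)/g(x,t)\bigr)$ and
$\chi(x,t)=\int_0^1\theta(x,st)\,ds$. Both are $\alpha$-H\"older, and they
agree at $t=0$. By \eqref{F},
\[
 \frac{g(x,0)}{F_x(t)}=\frac1t+\chi(x,t),\qquad t\,\partial_t\chi=\theta-\chi.
\]
Substituting in the definition of $u$ gives
\[
 u_{F_x}(t)=\frac{1-t\phi_1}{(1+t\phi_2)^2},
\]
where
\[
 \phi_1=\theta(x,t)-\chi(x,t),\qquad
 \phi_2=\frac{a}{a-t}\bigl(\chi(x,t)-\chi(x,a)\bigr).
\]
Both $\phi_i$ are $O((t-a)^\alpha)$, which proves the first claim. On passing
to $(x',a',t')$, the factor $a/(a-t)$ changes by $O(\epsilon)$, so each
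$\phi_i$ changes by $O(\epsilon^\alpha)$. The difference in the second claim is
thus both $O(t\epsilon^\alpha)$ and $O(t(t-a)^\alpha)$. Take the geometric mean
of these two bounds.
\end{proof}

A \emph{marked arc} $(K,y)$ consists of an arc $K=(a,b)$ with endpoints in
$\Gamma$ and a point $y\in K\cap\Gamma$. Its \emph{size} is
\[
 \sigma(K,y)=(y-a)(b-y)(b-a)^{\gamma-1}.
\]
A step $(y,y')$ carries it to a marked arc $(K',y')$ and changes the size by a
bounded factor. A \emph{$k$-descendant} of $(K,y)$ is a marked arc obtained by
at most $k$ such steps. The next result says that a step is nearly M\"obius on
$K$ unless $K$ has a large descendant.

\begin{prop}\label{distortion}
There are an integer $c$ and constants $\rho<1$ and $r_*>0$ with the following
property. Suppose all $(n+c)$-descendants of $(K,y)$ have length at most
$r\le r_*$. Let $\sigma_k$ be the supremum of the sizes of its
$(k+c)$-descendants. Then, for any step based at a point of $K$, the induced
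map on $\overline K\cap\Gamma$ extends to a $C^1$ diffeomorphism $h$ on
$\overline K$ such that, for $t\in[y,b]$, we have $\frac12\le u_h(t)\le2$ and
\begin{equation}\label{ubound}
 |u_h(t)-1|\le C\,\frac{(t-y)(t-a)^\gamma}{\sigma(K,y)}
 \sum_{k=0}^n\rho^k\sigma_k+C\rho^n r^\gamma.
\end{equation}
\end{prop}

\begin{proof}
Follow the marked point. On $\Gamma$, the map of the step is a composition of
at most three maps: the map of $(y,f^{\pm1}(y))$, a holonomy between two points
of one local stable leaf, and a holonomy between two points of one local
unstable leaf. This follows from local product structure in the leaf of the
marked point. The intermediate marked arcs are $c$-descendants of $(K,y)$ for a
uniform $c$.

We extend each factor separately. The extensions will change distances to the
marked point by a bounded factor and will satisfy $\log u=O(r^\gamma)$. As $u$
is multiplicative, it then suffices to bound $|\log u|$ for each factor by the
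right side of \eqref{ubound}.

Lemma~\ref{onestep} does this for the first factor. The unstable factor is the
stable factor for $f^{-1}$. So consider a marked arc, again written $(K,y)$,
and a point $y'$ in the local stable leaf of $y$. Take $y$ as the origin on
$K$. Put $y_k=f^k(y)$ and $y'_k=f^k(y')$, so that $d(y_k,y'_k)\le C\nu^k$.
Build $F_{y_k}$ and $F_{y'_k}$ from the same charts, and let $H_n$ be the
sliding map from $y_n$ to $y'_n$. Define
\[
 h=(F_{y'_{n-1}}\circ\dots\circ F_{y'_0})^{-1}\circ H_n\circ
 (F_{y_{n-1}}\circ\dots\circ F_{y_0}).
\]
For $k\le n$, the $k$-th image $K_k$ of $K$ along the orbit of $y$ has length
at most $r$. By \eqref{H}, its holonomy image at $y'_k$ has length at most
$Cr$. Since $f$ preserves the lamination, $h$ is well defined on $\overline K$
and agrees with the holonomy on $\Gamma$.

For $t\in\overline K$, write $t_k$ and $t'_k$ for the $k$-th images of $t$ and
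$h(t)$ along the two orbits. Let $\epsilon_k=\sup_{t\ne0}|\log(t'_k/t_k)|$. By
\eqref{H}, $\epsilon_n\le C\nu^n$. Since $\log g$ is Lipschitz, \eqref{F} gives
\[
 \epsilon_k\le\epsilon_{k+1}+C\nu^k+Cr\epsilon_k.
\]
For small $r_*$, downward induction yields $\epsilon_k\le C\nu^k$. In
particular, $h$ changes distances to the marked point by a bounded factor. Now
\[
 \log u_h(t)=\sum_{k<n}\bigl(D(y_k,a_k,t_k)-D(y'_k,a'_k,t'_k)\bigr)
 +\log u_{H_n}(t_n).
\]
By Lemma~\ref{onestep} and \eqref{H},
\begin{equation}\label{tele}
 |\log u_h(t)|\le C\sum_{k<n}\nu^{\gamma k}\,t_k(t_k-a_k)^\gamma
 +C\nu^n r^\alpha.
\end{equation}
This is $O(r^\gamma)$. Moreover,
\[
 \frac{t_k(t_k-a_k)^\gamma}{\sigma(K_k,y_k)}
 =\frac{t_k}{|a_k|}\cdot\frac{|K_k|}{b_k}\cdot
 \left(\frac{t_k-a_k}{|K_k|}\right)^\gamma.
\]
Each of the three ratios of lengths on the right changes by a factor at most
$e^{Cr^\alpha}$ when $k$ increases by one. Put $\rho=\nu^{\gamma/2}$, and take
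$r_*$ so small that $e^{3Cr^\alpha}\le\rho^{-1}$. Since
$\sigma(K_k,y_k)\le\sigma_k$, inequality \eqref{tele} gives the required bound.
\end{proof}

\section{The proof}\label{proof}

Let $X$ be an invariant saturated Borel set whose complement $B$ has positive
measure in every non-empty open set. Then $X$ contains no open accessibility
class, so $X\subset\Gamma$. The map of every step preserves $X$ and $B$.

For $0<\eta<1$, call an arc $(a,b)$ \emph{$\eta$-good} if, for every
$y\in(a,b)$,
\begin{equation}\label{good}
 \int_y^b\frac{\eta-\one_B(t)}{(t-a)^2}\,dt\ge0
 \qquad\text{and}\qquad
 \int_a^y\frac{\eta-\one_B(t)}{(b-t)^2}\,dt\ge0.
\end{equation}
Reversing the orientation exchanges the two conditions.

We use the following observation repeatedly. Suppose that a weight $w$
satisfies $\int_s^z(\eta-\one_B)w\ge0$ for all $s\in[y,z]$. If $\psi\ge0$ is
bounded and non-decreasing, then
\begin{equation}\label{mono}
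 \int_y^z(\eta-\one_B)\,\psi w\ge0.
\end{equation}
Indeed, $\psi$ is a superposition of indicator functions of terminal intervals.

\begin{lemma}\label{arcs}
Good arcs have the following properties.
\begin{enumerate}
\item If $(a,b)$ is $\eta$-good, $a'\le a$ and $y\in(a,b)$, then
\[
 \int_y^b\frac{\eta-\one_B(t)}{(t-a')^2}\,dt\ge0,\qquad
 |B\cap(y,b)|\le\eta(b-y).
\]
The mirror statements also hold. In particular, $X$ accumulates on both
endpoints from inside the arc.
\item The union of two intersecting $\eta$-good arcs is $\eta$-good. So is a
bounded increasing union of $\eta$-good arcs.
\item The supremum $r(\eta)$ of the lengths of $\eta$-good arcs tends to zero
with $\eta$.
\item On each vertical leaf, almost every point of $X$ lies in an $\eta$-good
arc.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use \eqref{mono} with $\psi=(t-a)^2/(t-a')^2$ and with $\psi=(t-a)^2$.

For (2), suppose the arcs are $(a,b)$ and $(a',b')$ with $a<a'<b<b'$. If
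$y>a'$, the first condition in \eqref{good} for $(a,b')$ follows from (1). If
$y\le a'$, split the integral at $b$ and apply (1) to the second part. The
other condition is symmetric. The inequalities pass to increasing unions by
continuity.

For (3), note first that $B$ has positive length in every arc. Otherwise that
arc would lie in $\Gamma$, and sliding it would produce an open set in which
$B$ is null. Hence, for each small $\ell$, the length of $B$ in subarcs of the
$T_i$ of length $\ell/C$ has a positive lower bound. If an $\eta$-good arc has
length at least $\ell$, then $B$ has length at most $\eta\ell$ in its terminal
subarc of length $\ell$. The endpoint lies in $\Gamma$, so a step maps this
subarc into some $T_i$. This bounds $\eta$ from below in terms of $\ell$.

For (4), put $\epsilon=\eta/4$. By the density theorem and Egorov's theorem,
almost every point of $X$ lies in an arc $(a,b)$ such that, for all
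$t\in(a,b)$,
\[
 |B\cap(a,t)|\le\epsilon(t-a),\qquad |B\cap(t,b)|\le\epsilon(b-t).
\]
We check that such an arc is $\eta$-good. Let $w=(t-a)^{-2}$. If $y$ is in the
right half of the arc, then $w$ varies by a factor at most $4$ on $(y,b)$, and
the first condition in \eqref{good} follows. If $y$ is in the left half, then
$\min\{w,w(y)\}$ is non-increasing, so
\[
 \int_y^b\one_B w\le\epsilon\int_a^b\min\{w,w(y)\}
 \le\frac{2\epsilon}{y-a}\le4\epsilon\int_y^b w.
\]
The second condition is symmetric.
\end{proof}

Let $U(\eta)$ be the union of all $\eta$-good arcs. For small $\eta$, its
components in each vertical leaf are $\eta$-good by (2) and (3). We call them
its \emph{maximal arcs}. A family of arcs is \emph{closed under steps} if every
step based in one of its members carries that member onto another member.

\begin{prop}\label{family}
For all sufficiently small $\eta_0$, there is a family of pairwise disjoint
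$2\eta_0$-good arcs which is closed under steps and whose union contains
$U(\eta_0)$.
\end{prop}

\begin{proof}
Put $r=r(2\eta_0)$. We define levels $\eta_0\le\eta_1\le\cdots$ inductively, as
long as they are at most $2\eta_0$. Write $U_j=U(\eta_j)$, and put
$U_j=\varnothing$ for $j<0$.

Suppose a step carries an $\eta_j$-good arc to an arc $I$. The \emph{hull} of
$I$ is its union with the maximal arcs of $U_j$ that meet it. Let $\eta_{j+1}$
be the least number, at least $\eta_j$, for which all such hulls are
$\eta_{j+1}$-good. Put $\delta_j=\eta_{j+1}-\eta_j$.

The maps of steps are uniformly $C^{1+\alpha}$, so each $I$ is
$\eta_j(1+Cr^\alpha)$-good. By Lemma~\ref{arcs}(2), the same holds for its
hull. Thus
\begin{equation}\label{crude}
 \delta_j\le C\eta_0r^\alpha.
\end{equation}
By construction, a step based in a maximal arc of $U_j$ carries that arc into
$U_{j+1}$.

Suppose first that $\eta_j\le2\eta_0$ for all $j$. Consider the components of
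$\bigcup_jU_j$ in the vertical leaves. They are $2\eta_0$-good, and a step
carries each of them into another. Considering the reverse step, we see that it
carries it onto the other. These components form the required family.

It remains to exclude the existence of a first index $N$ with
$\eta_{N+1}>2\eta_0$. Assume there is one. For $j\le N$, define
\[
 P_j=\sum_{i=1}^q\ \sum_J|J|^{1+\gamma},
\]
where $J$ runs over the components of $U_j\cap T_i$. This sequence is
non-decreasing, it vanishes for $j<0$, and $P_N\le Cr^\gamma$. Put $c_1=c+2$.
We claim that, for $0\le j\le N-c_1$ and $n=N-c_1-j$,
\begin{equation}\label{claim}
 \delta_j\le C\eta_0\left(\sum_{k=0}^n\rho^k
 \bigl(P_{j+k+c_1}-P_{j-k-c_1}\bigr)+\rho^nr^\gamma\right).
\end{equation}
We may assume $\delta_j>0$, and we write $\eta=\eta_j$ and $\delta=\delta_j$.

\medskip\noindent\emph{Choice of a marked arc.}
There is an arc $I$, the image under a step of an $\eta$-good arc $I_0$, whose
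hull $K=(a,b)$ is not $(\eta+\delta/2)$-good. Put $w=(t-a)^{-2}$. After
reversing the orientation if necessary, there is $y\in K$ with
\begin{equation}\label{fail}
 \int_y^b(\eta+\delta/2-\one_B)\,w<0.
\end{equation}
We arrange that $y\in\Gamma\setminus U_j$.

If $y$ lies in a maximal arc of $U_j$, replace it by the right endpoint of that
arc. By Lemma~\ref{arcs}(1), inequality \eqref{fail} persists, so the new point
is still in $K$. If $y\notin\Gamma$, replace it by the nearest point of
$\Gamma$ to its left. The interval crossed lies in $B$, so \eqref{fail}
persists again. The new point is in $K$ because $X$ accumulates on $a$ from the
right. It is not in $U_j$, because the endpoints of maximal arcs lie in
$\Gamma$.

We now have a marked arc $(K,y)$ with $K\subset U_{j+1}$ and $y\notin U_j$. In
particular, $y\in I$.

\medskip\noindent\emph{The sizes of its descendants.}
Let $(K',y')$ be an $l$-descendant with $j+1+l\le N$. Then
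$K'\subset U_{j+1+l}$, and so $|K'|\le r$. Also $y'\notin U_{j-l}$, since
otherwise the reversed steps would give $y\in U_j$.

Suppose moreover that $K'\subset T_i$, and let $s$ and $t$ be the lengths of
the two parts into which $y'$ cuts $K'$. The component of $U_{j+1+l}\cap T_i$
containing $y'$ extends at least these distances on the two sides of $y'$. No
component of $U_{j-l}\cap T_i$ crosses $y'$. The function
$(s+t)^{1+\gamma}-s^{1+\gamma}-t^{1+\gamma}$ increases in each variable, so
\[
 P_{j+1+l}-P_{j-l}\ge(s+t)^{1+\gamma}-s^{1+\gamma}-t^{1+\gamma}
 \ge2\gamma\,\sigma(K',y').
\]
The last inequality follows from $1-x^\gamma\ge\gamma(1-x)$ on $[0,1]$.

One further step carries any $(k+c)$-descendant into some $T_i$. Therefore
Proposition~\ref{distortion} applies to $(K,y)$, and
\begin{equation}\label{sizes}
 \sigma_k\le C\bigl(P_{j+k+c_1}-P_{j-k-c_1}\bigr)\qquad(0\le k\le n).
\end{equation}

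\medskip\noindent\emph{The increase in level.}
Apply Proposition~\ref{distortion} to the step which carries $I$ back to $I_0$.
Let $h$ be the resulting extension, put $u=u_h$, and let $z$ be the right
endpoint of $I$. The map $h$ preserves $B$ and sends $I$ onto the $\eta$-good
arc $I_0$. Lemma~\ref{arcs}(1) and a change of variables give
\begin{equation}\label{source}
 \int_s^z(\eta-\one_B)\,uw\ge0\qquad\text{for all }s\in[y,z].
\end{equation}
Either $z=b$, or $(z,b)$ is a terminal part of a maximal arc of $U_j$ contained
in $K$. In both cases, $\int_z^b(\eta-\one_B)w\ge0$.

Let $\psi(t)$ denote the right side of \eqref{ubound}. It is non-decreasing in
$t$. By \eqref{fail} and \eqref{source},
\[
 \frac\delta2\int_y^bw\le-\int_y^z(\eta-\one_B)w
 \le\int_y^z(\eta-\one_B)(u-1)w\le\int_y^z(\eta+\one_B)\,\psi w.
\]
Since $\frac12\le u\le2$, applying \eqref{mono} to the weight $uw$ gives
$\int_y^z\one_B\psi w\le4\eta\int_y^z\psi w$. Hence
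\begin{equation}\label{level}
 \delta\int_y^bw\le10\eta\int_y^b\psi w.
\end{equation}
For $t\in[y,b]$, we have $(t-y)/(t-a)\le(b-y)/(b-a)$. Thus
\begin{align*}
 \int_y^b(t-y)(t-a)^\gamma w
 &\le\frac{b-y}{b-a}\int_y^b(t-a)^{\gamma-1}\,dt\\
 &\le\frac{(b-y)^2}{\gamma(b-a)^{2-\gamma}}
 =\frac{\sigma(K,y)}{\gamma}\int_y^bw.
\end{align*}
Inserting this in \eqref{level} gives
$\delta\le C\eta\bigl(\sum_{k\le n}\rho^k\sigma_k+\rho^nr^\gamma\bigr)$.
Together with \eqref{sizes}, this proves \eqref{claim}.

\medskip\noindent\emph{Summation.}
Sum \eqref{claim} over $j$. For fixed $k$, the differences
$P_{j+k+c_1}-P_{j-k-c_1}$ add up to at most $2(k+c_1)P_N$. Using \eqref{crude}
for the last $c_1$ indices, we find
\[
 \eta_0<\sum_{j=0}^N\delta_j
 \le C\eta_0\Bigl(P_N\sum_{k\ge0}(k+c_1)\rho^k+r^\gamma\Bigr)
 \le C\eta_0r^\gamma.
\]
By Lemma~\ref{arcs}(3), this is impossible when $\eta_0$ is small.
\end{proof}

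\begin{lemma}\label{open}
Let $\J$ be a family of sufficiently short arcs, each meeting $\Gamma$ and
having its endpoints in $\Gamma$. If $\J$ is closed under steps, then its union
is open and $f$-invariant.
\end{lemma}

\begin{proof}
Take $J\in\J$ and $x\in J\cap\Gamma$. As $x'$ ranges over the ball of radius
$r_0$ about $x$ in its leaf, the steps $(x,x')$ carry $J$ to arcs which fill a
slab between the plaques through the endpoints of $J$. This slab is a
neighborhood of $J$, so the union is open.

Let $J'$ be the image of $J$ under the step $(x,f(x))$. The curve $f(J)$ is
short, passes through $f(x)$, and does not meet the two plaques bounding the
slab of $J'$. Hence it lies in that slab. The same argument applies to
$f^{-1}$.
\end{proof}

\begin{cor}\label{approx}
The union $U$ of the family in Proposition~\ref{family} is open and invariant.
It satisfies $m(X\setminus U)=0$ and $m(U\setminus X)\le C\eta_0$.
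\end{cor}

\begin{proof}
The first claim is Lemma~\ref{open}. The other two follow from
Lemma~\ref{arcs}(4) and (1), by Fubini's theorem in the charts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $f$ is transitive and that $Y$ is an invariant set such that $Y$
and $M\setminus Y$ both have positive measure. The \emph{essential interior} of
a set is the largest open set in which it has full measure. The essential
interiors of $Y$ and $M\setminus Y$ are disjoint and invariant, so one of them
is empty. Say it is that of $Y$. By Theorem~\ref{bw}, the set $X$ of density
points of $Y$ satisfies the standing assumptions of this section.

For every small $\eta_0$, the set $U$ of Corollary~\ref{approx} is non-empty,
and hence dense. It is a union of arcs of length at most $r(2\eta_0)$, each
meeting $X$ in positive length. Letting $\eta_0\to0$ and using Fubini's
theorem, we see that $X$ has positive measure in every non-empty open set.
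Therefore the set $X'$ of density points of $M\setminus Y$ also satisfies the
standing assumptions.

Fix a family $\J$ for $X$ whose union $U$ satisfies $m(U\setminus X)<m(X')$.
Let $\J'$ be a family given by Proposition~\ref{family} for $X'$. Divide it
into the subfamily $\J'_1$ of arcs contained in $U$ and the remaining subfamily
$\J'_2$.

An arc of $\J'_1$ lies in a single arc of $\J$, so $\J'_1$ is closed under
steps. Since steps are reversible, so is $\J'_2$. By Lemma~\ref{open}, the
unions of these two subfamilies are disjoint invariant open sets.

The set $X'$ has positive measure in a ball whose closure lies in $U$. So
$\J'_1$ is non-empty if the arcs of $\J'$ are short enough, as we may assume.
By transitivity, $\J'_2$ is then empty. Thus almost every point of $X'$ lies in
$U$, which contradicts $m(U\setminus X)<m(X')$.
\end{proof}

\section{Ergodic components}\label{compsec}

Corollary~\ref{approx} does not use transitivity, and it gives the general
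statement.

\begin{proof}[Proof of Theorem~\ref{components}]
Let $Y$ be invariant and measurable, and let $O$ be its essential interior.
Then $O$ is open and invariant, and $Y\setminus O$ has empty essential
interior. Apply Corollary~\ref{approx} to the set of density points of
$Y\setminus O$. For each $i\ge1$, we obtain an invariant open set $V_i$ such
that $O\cup V_i$ contains almost all of $Y$ and
$m((O\cup V_i)\setminus Y)<1/i$. The intersection of the sets $O\cup V_i$
agrees with $Y$ up to measure zero.

For the second claim, take a countable dense set of continuous functions. Apply
the first claim to the sets where their Birkhoff averages exceed given rational
numbers, and discard the countably many null sets which arise. A point lies in
an invariant open set exactly when its orbit closure meets that set. Hence, on
what remains, the orbit closure determines all Birkhoff averages.

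Conversely, almost every point is generic for an invariant measure whose
support contains it. The orbit closure of such a point equals that support, and
so it is determined by the Birkhoff averages.
\end{proof}

\section{Periodic leaves}\label{leafsec}

\begin{proof}[Proof of Corollary~\ref{leaf}]
If $f$ is not ergodic, Theorem~\ref{main} gives a non-empty invariant open set
$O$ with $\overline O\ne M$. By Theorem~\ref{bw}, the density points of $O$
form a saturated set lying between $O$ and $\overline O$. The stable and
unstable foliations are continuous, so $\overline O$ is saturated. A dense
accessibility class would meet $O$ and hence lie in $\overline O$, which is
impossible.

The same argument shows that the closure of $M\setminus\overline O$ is
saturated. So the boundary of $\overline O$ is closed, invariant and saturated.
It is non-empty because $M$ is connected. It is nowhere dense, so it is
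contained in $\Gamma$. Proposition~\ref{boundary} now provides the required
leaf.
\end{proof}

\begin{remark}
Corollary~\ref{leaf} reduces the higher-dimensional form of
Conjecture~\ref{hhu}, for $C^{2+\beta}$ systems, to a topological question:
must a system with such a periodic leaf also have a compact one? We do not
answer this question. In the setting of \cite[Theorem 5.1]{HU}, no such
periodic leaf exists, by \cite[Proposition 5.2]{HU}. For $C^{2+\beta}$ systems,
the non-ergodic alternative in that theorem therefore never occurs.
\end{remark}

\end{document}
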